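\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\haar}{\mathsf{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
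\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\cyc}{cyc}

\title[Character varieties of free groups]{Measure-preserving transformations of character varieties of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be a free group of rank $n\ge3$ and $K$ a compact simply connected simple Lie group with centre $Z$. The group $\Aut(F_n)$ acts on $\Hom(F_n,K)=K^n$ preserving the Haar measure, and Goldman and Gelander proved that this action is ergodic. We show that it is as large as its symmetries allow: every measure-preserving transformation of $K^n$ which commutes with $Z^n\rtimes\Aut(K)$ is a limit in measure of automorphisms of $F_n$. This is an analogue for Lie groups of Gilman's theorem on the alternating quotients of $\Aut(F_n)$. We deduce an explicit decomposition of $L^2(K^n/K)$ into irreducible representations of $\Out(F_n)$, and we show that the number of summands is finite for every compact semisimple group. This solves the free group version of a problem of Goldman. The main tool is a Stone--Weierstrass theorem for measurable maps with values in $K$.
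\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$ and $K$ a compact connected Lie group. The space $\Hom(F_n,K)=K^n$ carries the Haar probability measure $\mu$, and $\Aut(F_n)$ acts on it by precomposition, preserving $\mu$. This induces an action of $\Out(F_n)$ on the \textbf{character variety} $K^n/K$, the quotient by simultaneous conjugation.

For $n\ge3$ the action on the character variety is ergodic. This is due to Goldman \cite{goldman-free} for $K=\SU(2)$, and to Gelander \cite{gelander} in general, who also proved ergodicity on $K^n$. Ergodicity only describes the invariant vectors of the unitary representation $L^2(K^n/K)$. In the parallel setting of mapping class groups, Goldman \cite{goldman-problems} posed the problem of decomposing the whole representation into irreducibles. In this paper we solve that problem for free groups and semisimple $K$, by computing the closure of the action.

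From now on, a \textbf{simple group} is a compact, connected and simply connected Lie group with simple Lie algebra. Let $K$ be simple, with centre $Z$. The compact group $S_n:=Z^n\rtimes\Aut(K)$ acts on $K^n$ by
\begin{equation}\label{eq-symmetries}
(z,\theta)\cdot(x_1,\dots,x_n)=(z_1\theta(x_1),\dots,z_n\theta(x_n)).
\end{equation}
This action is normalized by $\Aut(F_n)$, and it commutes with the kernel $\IA_n$ of $\Aut(F_n)\to\GL(n,\Z)$. Our main result says that, measurably, there is no other constraint.

\vspace{5pt}
{\bf Main Theorem} (Theorem \ref{th-main}). {\it Let $n\ge3$ and let $K$ be simple. Every invertible measure-preserving transformation of $K^n$ which commutes with $S_n$ is a limit in measure of elements of $\IA_n$. In particular, $\Out(F_n)$ has dense image in the group of all invertible measure-preserving transformations of $K^n/S_n$.}
\vspace{5pt}

Note that $K^n/S_n$ is the quotient of the character variety by the finite group $Z^n\rtimes\Out(K)$. The theorem also holds simultaneously for any finite number of non-isomorphic simple groups. A group and its closure have the same closed invariant subspaces, and this leads to the following.

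\vspace{5pt}
{\bf Corollary} (Corollaries \ref{cor-simple} and \ref{cor-semisimple}). {\it Let $n\ge3$. For every compact connected semisimple Lie group $K$, the representation $L^2(K^n/K)$ of $\Out(F_n)$ is a finite sum of irreducible representations. If $K$ is simple, the non-trivial ones are indexed by the $\Out(K)$-conjugacy classes of pairs $(Z',\sigma)$, where $Z'$ is a subgroup of $Z$ and $\sigma$ is an irreducible representation of its stabilizer in $\Out(K)$.}
\vspace{5pt}

For example, the orthogonal complement of the constants is irreducible for $G_2$, $F_4$ and $E_8$, and it has two irreducible summands for $\SU(2)$. The bound $n\ge3$ in the Main Theorem is sharp, since $\IA_2$ consists of inner automorphisms and so acts trivially on $K^2/K$.

The proof has two parts. First we show that every measurable map $K^m\to K$ with the same symmetries as a commutator is a limit in measure of \textbf{word maps}, for $m\ge2$. It is easy to prescribe approximately the values of a word at finitely many inequivalent generating tuples. The difficulty is to keep the errors under control on a set of large measure. We do this with random words, by iterating an operation on probability measures which contracts those supported near the identity and traps those close to the Haar measure --- see Lemma \ref{lemma-two-regimes}. The outcome is a random word which is almost uniformly distributed on a prescribed measurable set and almost trivial outside it.

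It follows that the closure of $\IA_n$ contains all \textbf{shears}, that is, the transformations multiplying one coordinate by an equivariant measurable function of the others. In the second part we show that shears generate a dense subgroup of the centralizer of $S_n$. Suitable commutators of shears permute three small sets cyclically, and these permutations can be assembled to approximate any given transformation.

The paper is organized as follows. In Section \ref{section-symmetries} we describe the action of $S_n$ and its centralizer. In Section \ref{section-words} we prove the approximation by word maps, as a consequence of a general Stone--Weierstrass theorem. Section \ref{section-shears} studies the group generated by the shears. In Section \ref{section-closure} we prove the Main Theorem and decompose $L^2(K^n)$ and $L^2(K^n/K)$. We finish with applications to joinings and to normal subgroups.

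The closest precedent for the Main Theorem concerns a \textbf{finite simple group} $G$. Gilman \cite{gilman} proved that, if $G$ is non-abelian and generated by $n-2$ elements, then $\Aut(F_n)$ acts as the alternating or symmetric group on one of its orbits of generating $n$-tuples modulo $\Aut(G)$. We refer to Lubotzky's survey \cite{lubotzky-survey} for the analogy between finite and compact groups in this subject. For compact Lie groups, besides \cite{goldman-free,gelander}, we mention Fisher's application of ergodicity to the \textbf{spectral gap conjecture} \cite{fisher}, and the work of Cantat, Dupont and Martin-Baillon on orbit closures and invariant measures when $n$ is large in terms of $K$. To our knowledge, neither the closure of the action nor the decomposition of $L^2(K^n/K)$ was known for any semisimple $K$ and $n\ge3$.

Several ingredients of the proof have classical counterparts. For finite simple groups, the interpolation of equivariant maps by words rests on a theorem of Hall \cite{hall}, and was exploited by Ab\'ert \cite{abert} and Lubotzky \cite{lubotzky-words}. The use of commutators to intersect supports goes back to Maurer--Rhodes \cite{maurer-rhodes}. The contraction of commutators near the identity is the basis of Thom's \textbf{almost laws} \cite{thom}, which are non-trivial words uniformly close to the constant map. The production of 3-cycles as commutators is a standard device in the theory of permutation groups, and the exhaustion arguments of Section \ref{section-shears} are of the kind used for \textbf{full groups} --- see \cite{kechris-global}.

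Our approximations are in measure only. It would be interesting to know the closure of $\IA_n$ in the smooth topology on the set of generating tuples, and whether some single automorphism of $F_n$ acts ergodically. We do not address these questions here.

\section{Representations of free groups and their symmetries}\label{section-symmetries}

Let $K$ be a simple group with centre $Z$ and Haar probability measure $\haar$. We equip $K$ and $K/Z$ with the distances given by the Killing form, which are bi-invariant and $\Aut(K)$-invariant. The corresponding product distance $d$ on $K^m$ is invariant under the action (\ref{eq-symmetries}) of $S_m$. We will also use the function
\begin{equation}\label{eq-h}
h(g):=\tr\Ad(g).
\end{equation}
It is real analytic, it satisfies $h(z\theta(g))=h(g)$ for $z\in Z$ and $\theta\in\Aut(K)$, and $h(g)=h(1)$ if and only if $g\in Z$.

\subsection{Generating tuples}

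Denote by $\Omega_m\subset K^m$ the Borel set of tuples which generate a dense subgroup. It is $S_m$-invariant, because a closed subgroup $H$ with $HZ=K$ has finite index, hence is equal to $K$.

\begin{lemma}\label{lemma-transversal}
Let $m\ge2$. The set $\Omega_m$ has full measure and $S_m$ acts freely on it. There are a Borel set $Y_m\subset\Omega_m$ and an atomless probability measure $\nu_m$ on $Y_m$ such that the action map $S_m\times Y_m\to\Omega_m$ is a Borel isomorphism, taking the product of the Haar measure and $\nu_m$ to the Haar measure of $K^m$.
\end{lemma}
\begin{proof}
Almost every $x_1\in K$ generates a dense subgroup of a maximal torus. Only finitely many closed subgroups contain that torus, and the proper ones are null. Hence $\Omega_m$ has full measure. If $(z,\theta)$ fixes $x\in\Omega_m$, then $\theta$ is the identity on a dense subgroup of $K/Z$, so $\theta=\id$ and $z=1$. A continuous action of a compact metrizable group on a Polish space has a Borel transversal \cite[Theorem 12.16]{kechris-classical}. The measure is a product by uniqueness of the Haar measure of $S_m$. Finally, $\nu_m$ has no atoms because the orbits have dimension $\dim K<\dim K^m$.
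\end{proof}

The next statement is Goursat's lemma.

\begin{lemma}\label{lemma-goursat}
Let $K$ and $K'$ be simple groups, and let $x:F_m\to K$ and $x':F_m\to K'$ have dense images. Then either $(x,x')([F_m,F_m])$ is dense in $K\times K'$, or there is an isomorphism $\theta:K\to K'$ such that $x'$ and $\theta\circ x$ agree modulo the centre.
\end{lemma}
\begin{proof}
Let $H$ be the closure of $(x,x')(F_m)$. If $H=K\times K'$, the first alternative holds because this group is perfect. Otherwise, the Lie algebra of $H$ is a proper subalgebra which surjects onto both simple factors. It is therefore the graph of an isomorphism, which integrates to $\theta:K\to K'$. Every $(g,g')\in H$ normalizes this graph, which means that $\Ad(g')=\Ad(\theta(g))$.
\end{proof}

\subsection{The centralizer of the symmetries}\label{section-centralizer}

Sets and maps on a probability space are considered up to null sets. Let $\Aut(K^n,\mu)$ be the group of invertible measure-preserving transformations of $K^n$, with the topology of convergence in measure. This agrees with the strong operator topology on $L^2(K^n)$, so $\Aut(K^n,\mu)$ is a topological group --- see \cite[Section 1]{kechris-global}.

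\begin{definition}
We denote by $\Cc_n(K)$ the centralizer of $S_n$ in $\Aut(K^n,\mu)$. A measurable subset of $K^n$ is \textbf{saturated} if it is $S_n$-invariant.
\end{definition}

The group $\Cc_n(K)$ is closed. It contains the image of $\IA_n$, since $\IA_n$ acts trivially on $Z^n=\Hom(F_n,Z)$. If $T\in\Cc_n(K)$ then, by Fubini's theorem, $s^{-1}T(sy)$ is essentially independent of $s\in S_n$ for almost every $y\in Y_n$. Thus $\Cc_n(K)$ consists precisely of the transformations
\begin{equation}\label{eq-centralizer}
s\cdot y\longmapsto s\,c(y)\cdot\overline T(y),
\end{equation}
where $c:Y_n\to S_n$ is measurable and $\overline T\in\Aut(Y_n,\nu_n)$. We always use these representatives, which are strictly equivariant.

\begin{remark}\label{remark-shrinking}
Let $T_1,\dots,T_k\in\Cc_n(K)$, and let $D$ be a saturated set such that $T_1x,\dots,T_kx$ lie in distinct $S_n$-orbits for every $x\in D$. Then $D$ is a countable disjoint union of saturated sets $D'$ such that $T_1D',\dots,T_kD'$ are pairwise disjoint. Indeed, the points of $Y_n$ are separated by a countable algebra of Borel sets.
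\end{remark}

\section{Equivariant maps as limits of word maps}\label{section-words}

\subsection{Conjugation-invariant measures}

Let $\Pp$ be the compact convex set of conjugation-invariant probability measures on the simple group $K$, with the weak topology. We call $\alpha\in\Pp$ \textbf{non-degenerate} if $\alpha(Z)<1$. Given probability measures $\alpha$ and $\beta$, we write $\alpha*\beta$ and $[\alpha,\beta]$ for the laws of $gg'$ and $[g,g']$, where $g$ and $g'$ are independent with laws $\alpha$ and $\beta$. Both operations are continuous and preserve $\Pp$.

\begin{lemma}\label{lemma-non-degenerate}
The following hold.
\begin{enumerate}
\item If $\alpha,\beta\in\Pp$ are non-degenerate, so is $[\alpha,\beta]$.
\item The powers $\alpha^{*M}$ converge to $\haar$ as $M\to\infty$, uniformly for $\alpha$ in any compact set of non-degenerate elements of $\Pp$.
\end{enumerate}
\end{lemma}
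\begin{proof}
The supports of $\alpha$ and $\beta$ contain non-central conjugacy classes, each of which generates a dense subgroup of $K/Z$. If $[\alpha,\beta]$ were supported in $Z$, these two subgroups would commute. This proves (1).

Let $\pi$ be a non-trivial irreducible representation of $K$, with character $\chi$. By Schur's lemma $\pi(\alpha)$ is the scalar $\chi(1)^{-1}\int\chi\,d\alpha$. The elements $g$ with $|\chi(g)|=\chi(1)$ are those for which $\pi(g)$ is scalar. They form a proper closed normal subgroup, so they lie in $Z$. Hence $|\pi(\alpha)|<1$ for non-degenerate $\alpha$, with a uniform bound on compact sets. Now (2) follows from the Peter--Weyl theorem.
\end{proof}

Fix an embedding of $K$ in a unitary group and set $|g|:=\|g-1\|$, using the operator norm. This function is conjugation-invariant, and
\begin{equation}\label{eq-norm}
|gg'|\le|g|+|g'|,\qquad |[g,g']|\le2|g||g'|.
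\end{equation}
Fix also a continuous class function $\psi:K\to[0,1]$ which vanishes on $Z$ and satisfies $\int\psi\,d\haar>1/2$. Then
\[
\Qq:=\Big\{\alpha\in\Pp\;:\;\int\psi\,d\alpha\ge1/2\Big\}
\]
is a compact convex set of non-degenerate measures.

\begin{lemma}\label{lemma-two-regimes}
For every large enough integer $M$, the map $\Phi(\alpha):=[\alpha,\alpha]^{*M}$ has the following properties.
\begin{enumerate}
\item $\Phi(\Qq)\subset\Qq$.
\item If $\alpha$ is supported in $\{|g|\le1/(4M)\}$, then the iterates $\Phi^k(\alpha)$ converge to $\delta_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lemma-non-degenerate} (1), the measures $[\alpha,\alpha]$ with $\alpha\in\Qq$ form a compact set of non-degenerate measures. Since $\int\psi\,d\haar>1/2$, the first property follows from Lemma \ref{lemma-non-degenerate} (2). If $\alpha$ is supported in $\{|g|\le r\}$ with $r\le1/(4M)$, then by (\ref{eq-norm}) the measure $\Phi(\alpha)$ is supported where $|g|\le2Mr^2\le r/2$. This gives the second property.
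\end{proof}

\subsection{A Stone--Weierstrass theorem}

Let $(Y,\nu)$ be a standard Borel probability space and $\Lambda$ a countable group. Suppose that for each $y\in Y$ we are given a simple group $K_y$, taken from a fixed finite list, and a homomorphism $\rho_y:\Lambda\to K_y$ with dense image, both depending on $y$ in a Borel way. This subsection proves the following result.

\begin{theorem}\label{th-stone-weierstrass}
Assume that $(\rho_y,\rho_{y'})$ has dense image in $K_y\times K_{y'}$ whenever $y\ne y'$. Then every measurable map $y\mapsto f(y)\in K_y$ is a limit in measure of maps $y\mapsto\rho_y(w)$ with $w\in\Lambda$.
\end{theorem}

We choose $\psi$ and $|\cdot|$ for each group in the list, and one integer $M$ for which Lemma \ref{lemma-two-regimes} holds for all of them.

\begin{definition}
A measurable family $\kappa=(\kappa_y)_{y\in Y}$ of probability measures on the groups $K_y$ is \textbf{attainable} if it is a limit, in $\nu$-measure and for the weak topology, of families $((\rho_y)_*p)_{y\in Y}$, where $p$ is a probability measure on $\Lambda$. Given a measurable set $B\subset Y$, we denote by $\haar^B$ the family equal to the Haar measure on $B$ and to $\delta_1$ outside $B$.
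\end{definition}

Convergence in measure is metrizable, so the set of attainable families is closed. It is convex. It is also stable under convolution and commutators, because these operations are continuous and commute with push-forward by homomorphisms. For the same reason, it is stable under conjugating one random element by another independent one.

The family $\haar^Y$ is attainable. Indeed, let $p$ have full support in $\Lambda$. By the Kawada--It\^o theorem \cite{kawada-ito}, the Ces\`aro averages of the convolution powers of $(\rho_y)_*p$ converge to the Haar measure of the closed subgroup generated by its support, which is $K_y$.

Let $\Bb$ be the collection of measurable sets $B$ such that $\haar^B$ is attainable.

\begin{lemma}\label{lemma-lattice}
If $\kappa$ is an attainable family of conjugation-invariant measures, then
\[
B(\kappa):=\{y\in Y\;:\;\kappa_y\text{ is non-degenerate}\}
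\]
belongs to $\Bb$. Moreover, $\Bb$ is closed under finite unions, finite intersections and limits in measure.
\end{lemma}
\begin{proof}
Outside $B(\kappa)$ we have $[\kappa_y,\kappa_y]=\delta_1$. By Lemma \ref{lemma-non-degenerate}, the convolution powers of $[\kappa,\kappa]$ therefore converge pointwise to $\haar^{B(\kappa)}$. Unions and intersections are given by
\[
\haar^{B\cup B'}=\haar^B*\haar^{B'},\qquad B\cap B'=B\big([\haar^B,\haar^{B'}]\big).
\]
The statement on limits holds because the set of attainable families is closed.
\end{proof}

For $w\in\Lambda$, set
\[
P_w:=\{y\;:\;\psi(\rho_y(w))>1/2\},\qquad N_w:=\{y\;:\;|\rho_y(w)|<1/(4M)\}.
\]

\begin{lemma}\label{lemma-separating-set}
For every $w\in\Lambda$ there exists $B_w\in\Bb$ which, up to null sets, contains $P_w$ and is disjoint from $N_w$.
\end{lemma}
\begin{proof}
Let $\kappa^0_y$ be the invariant probability measure on the conjugacy class of $\rho_y(w)$. This family is attainable, since it is obtained by conjugating $\rho_y(w)$ by a Haar random element. Hence so are the families $\kappa^k:=\Phi^k(\kappa^0)$. By Lemma \ref{lemma-two-regimes} they take values in $\Qq$ on $P_w$, and they converge to $\delta_1$ on $N_w$.

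The sequence need not converge elsewhere, so we pass to convex combinations. Integration against a suitable sequence of continuous functions embeds each $\Pp$ affinely and homeomorphically in $\ell^2$. Then $(\kappa^k)$ is a bounded sequence in the Hilbert space $L^2(Y;\ell^2)$. Let $\kappa$ be the weak limit of a subsequence. By dominated convergence, $\kappa=\delta_1$ on $N_w$. By Mazur's lemma, $\kappa$ is a norm limit of convex combinations of the $\kappa^k$. Thus $\kappa$ is an attainable family with values in $\Pp$, and with values in $\Qq$ on $P_w$. We take $B_w:=B(\kappa)$.
\end{proof}

\begin{lemma}\label{lemma-all-sets}
Under the assumption of Theorem \ref{th-stone-weierstrass}, every measurable set $B\subset Y$ belongs to $\Bb$.
\end{lemma}
\begin{proof}
Choose a compatible Polish topology on $Y$ and let $\epsilon>0$. By Lusin's theorem there are compact sets $A\subset B$ and $A'\subset Y\setminus B$, with $\nu(A\cup A')>1-\epsilon$, on whose union $K_y$ is locally constant and all the maps $y\mapsto\rho_y(w)$ are continuous. The sets $P_w$ and $N_w$ then meet $A\cup A'$ in relatively open subsets.

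Fix $y\in A$. For each $y'\in A'$, the density assumption provides $w$ with $y\in P_w$ and $y'\in N_w$. Finitely many of these sets $N_w$ cover $A'$. The intersection of the corresponding sets $B_w$ lies in $\Bb$ and, up to null sets, it contains a neighbourhood of $y$ in $A$ and misses $A'$. By compactness of $A$, a finite union of such intersections contains $A$ and misses $A'$. This element of $\Bb$ differs from $B$ by a set of measure less than $\epsilon$, and we conclude by Lemma \ref{lemma-lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-stone-weierstrass}]
Fix $\epsilon>0$, and let $\eta>0$ be a lower bound for the Haar measure of the open balls of radius $\epsilon$ in the groups $K_y$. Set
\[
G_w:=\{y\;:\;d(\rho_y(w),f(y))<\epsilon\},\qquad t:=\sup_{w\in\Lambda}\nu(G_w).
\]
We have to show that $t=1$. Given $w$, let $B:=Y\setminus G_w$. By Lemma \ref{lemma-all-sets}, there are probability measures $p_k$ on $\Lambda$ such that $(\rho_y)_*p_k\to\haar^B_y$ for almost every $y$. The open ball
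\[
O_y:=\{g\in K_y\;:\;d(\rho_y(w)g,f(y))<\epsilon\}
\]
contains $1$ if $y\in G_w$, and it always has Haar measure at least $\eta$. By Fatou's lemma and the lower semicontinuity of the measure of an open set,
\[
t\ge\liminf_k\sum_{w'\in\Lambda}p_k(w')\,\nu(G_{ww'})
=\liminf_k\int_Y\big((\rho_y)_*p_k\big)(O_y)\,d\nu
\ge\nu(G_w)+\eta\,(1-\nu(G_w)).
\]
Letting $\nu(G_w)$ tend to $t$ gives $t\ge t+\eta(1-t)$, so $t=1$.
\end{proof}

\subsection{Word maps}

\begin{definition}
A measurable map $f:K^m\to K$ is \textbf{equivariant} if $f((z,\theta)\cdot x)=\theta(f(x))$ for all $(z,\theta)\in S_m$ and $x\in\Omega_m$.
\end{definition}

Every $w\in[F_m,F_m]$ defines an equivariant map $x\mapsto w(x)$. By Lemma \ref{lemma-transversal}, an equivariant map may be prescribed arbitrarily on $Y_m$, and it is determined almost everywhere by this restriction.

\begin{corollary}\label{cor-words}
Let $m\ge2$, let $K_1,\dots,K_r$ be pairwise non-isomorphic simple groups and let $f_i:K_i^m\to K_i$ be equivariant maps. There is a sequence in $[F_m,F_m]$ whose word maps converge in measure to $f_i$ for every $i$.
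\end{corollary}
\begin{proof}
Let $Y$ be the disjoint union of the transversals $Y_m$ of the groups $K_i$, with the average of their measures, and let $\Lambda:=[F_m,F_m]$. Each point of $Y$ restricts to a homomorphism on $\Lambda$ with dense image, and the assumption of Theorem \ref{th-stone-weierstrass} holds by Lemma \ref{lemma-goursat}. We obtain convergence in measure on each transversal. The function $d(w(x),f_i(x))$ is $S_m$-invariant, so this implies convergence in measure on $K_i^m$.
\end{proof}

\begin{remark}
Since $\nu_2$ is atomless, every $\Aut(K)$-invariant probability measure on $K$ is the law of an equivariant map $K^2\to K$. Hence every such measure is a weak limit of laws of word maps in two variables.
\end{remark}

\section{The group generated by the shears}\label{section-shears}

Fix a simple group $K$ and $n\ge3$. Write $\Cc:=\Cc_n(K)$ and $Y:=Y_{n-1}$. For $x\in K^n$, denote by $\hat x_j\in K^{n-1}$ the tuple obtained by deleting $x_j$.

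\begin{definition}
A \textbf{shear} is an element of $\Cc$ which replaces one coordinate $x_j$ by $x_jf(\hat x_j)$, where $f:K^{n-1}\to K$ is equivariant, and keeps the other coordinates.

Let $T\in\Cc$ and let $D$ be a saturated set disjoint from $TD$. The \textbf{swap} $\sw(T,D)\in\Cc$ is the involution equal to $T$ on $D$, to $T^{-1}$ on $TD$ and to the identity elsewhere.
\end{definition}

\begin{proposition}\label{prop-shears}
The closed subgroup $G\le\Cc$ generated by the shears is equal to $\Cc$.
\end{proposition}

The proof takes up the rest of the section. We will repeatedly use that a countable product of elements of $G$ with disjoint supports converges in measure, and so belongs to $G$. If $T_1D,\dots,T_kD$ are pairwise disjoint, a permutation $\pi$ of the indices defines a transformation $T_ix\mapsto T_{\pi(i)}x$ for $x\in D$, extended by the identity. We refer to it as a permutation of the \textbf{blocks} $T_iD$.

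\subsection{Cycles of length three}

\begin{lemma}\label{lemma-commutator}
Let $\alpha$ and $\beta$ be bijections of a set, equal to the identity outside subsets $U$ and $V$ respectively. Set $D:=U\cap V$, and assume that $\alpha D\cap V=\beta D\cap U=\emptyset$. Then $\alpha\beta\alpha^{-1}\beta^{-1}$ is a cyclic permutation of the blocks $D$, $\alpha D$ and $\beta D$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the transposition of the blocks $D$ and $\alpha D$. It agrees with $\alpha$ on $V$, so $\alpha\beta\alpha^{-1}=\sigma\beta\sigma$. Since $\beta$ is the identity on $\alpha D$, the element $\beta\sigma\beta^{-1}$ is the transposition of $\beta D$ and $\alpha D$. The commutator is the product of these two transpositions.
\end{proof}

For $a\in K$, let $s_j^a$ be the shear of the $j$-th coordinate given by the equivariant map which is constant and equal to $a$ on $Y$. Then $s_j^b\circ s_j^a=s_j^{ab}$.

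Fix $j$. Almost every $S_n$-orbit contains a point with $\hat x_j\in Y$, and this point is unique up to multiplying $x_j$ by an element of $Z$. In this way saturated sets are identified with measurable subsets of $Y\times K/Z$, and $\mu$ corresponds to the product measure. The shear $s_j^a$ acts by right multiplication on the second factor, so we write $Da:=s_j^aD$. If $D$, $Da$ and $Db$ are pairwise disjoint, we denote by $\cyc(D;a,b)\in\Cc$ the cyclic permutation of these three blocks, in this order.

\begin{lemma}\label{lemma-cycles}
All the transformations $\cyc(D;a,b)$ belong to $G$.
\end{lemma}
\begin{proof}
We may assume that $1$, $a$ and $b$ are distinct modulo $Z$, since otherwise $D$ is null. As $n\ge3$, we can choose indices $k$ and $l$ such that $j,k,l$ are distinct. Let $e:=|Z|$. The substitution $x_k\mapsto x_kx_l^e$ in the tuple $\hat x_j$ commutes with $S_{n-1}$, so it induces a transformation $\tau$ of $Y$. At a fixed point of $\tau$ we have $h(x_kx_l^e)=h(x_k)$, with $h$ as in (\ref{eq-h}). This analytic equation fails when $x_k=1$ and $x_l^e\notin Z$, so the fixed points form a null set. Hence every measurable subset of $Y$ is a countable disjoint union of sets $W$ satisfying
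\begin{equation}\label{eq-W}
\tau W\cap W=\emptyset.
\end{equation}

First let $D=W\times B$, where $W$ satisfies (\ref{eq-W}) and $B\subset K/Z$ is an open ball centred at $1$ such that $B$, $Ba$ and $Bb$ are pairwise disjoint. Let $\alpha$ be the shear equal to $s_j^a$ on $U:=W\times K/Z$ and to the identity elsewhere. Since $B$ is $\Aut(K)$-invariant, the saturated set $V:=Y\times B$ is just $\{x:x_jZ\in B\}$. Thus the transformation $\beta$ which replaces $x_k$ by $x_kx_l^e$ on $V$, and is the identity elsewhere, is a shear of the $k$-th coordinate.

We have $U\cap V=D$. Moreover $\alpha D$ misses $V$, and $\beta D$ misses $U$ by (\ref{eq-W}). By Lemma \ref{lemma-commutator}, $G$ contains a cyclic permutation of $D$, $Da$ and $\beta D$. Likewise, it contains one of $D$, $Db$ and $\beta D$. These generate the alternating group on the four blocks, which contains $\cyc(D;a,b)$.

Next, conjugation by $s_j^g$ takes $\cyc(W\times B;gag^{-1},gbg^{-1})$ to $\cyc(W\times Bg;a,b)$. The lemma therefore holds for balls with any centre.

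Now let $O\subset K/Z$ be an open set such that $O$, $Oa$ and $Ob$ are pairwise disjoint. The collection of measurable $D\subset Y\times O$ with $\cyc(D;a,b)\in G$ is closed under countable disjoint unions and limits in measure. By Vitali's covering theorem, every open subset of $O$ is a countable disjoint union of balls, up to a null set. So the collection contains all products of a measurable subset of $Y$ with an open subset of $O$. By regularity it contains all measurable rectangles, hence all measurable subsets of $Y\times O$. The general case follows by covering $K/Z$ with finitely many such sets $O$ and partitioning $D$ accordingly.
\end{proof}

\subsection{Swaps}

\begin{lemma}\label{lemma-coordinate-swaps}
All the swaps $\sw(s_j^a,D)$ belong to $G$.
\end{lemma}
\begin{proof}
It suffices to show that, if $\mu(D)>0$, there is a saturated $D'\subset D$ of positive measure with $\sw(s_j^a,D')\in G$. Indeed, a maximal disjoint family of such subsets is then countable and exhausts $D$.

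By Fubini's theorem, $\mu(D\cap Dg^{-1})>0$ for a set of $g\in K$ of positive measure. Choose such a $g$ with $1,a,g,ga$ distinct modulo $Z$. By Remark \ref{remark-shrinking}, there is a saturated set $D_1\subset D\cap Dg^{-1}$ of positive measure such that $D_1$, $D_1a$, $D_1g$ and $D_1ga$ are pairwise disjoint. By Lemma \ref{lemma-cycles}, $G$ contains the alternating group on these four blocks. Setting $D':=D_1\cup D_1g$, the swap $\sw(s_j^a,D')$ is a product of two transpositions of blocks, so it lies in $G$.
\end{proof}

\begin{lemma}\label{lemma-transport}
Let $P,Q\subset K^n$ be sets of positive measure, not necessarily saturated. There exist $T\in\Cc$ and a compact set $P_0\subset P$ of positive measure such that $TP_0\subset Q$, and such that $\sw(T,S_nP_0)$ is defined and belongs to $G$.
\end{lemma}
\begin{proof}
For $a=(a_1,\dots,a_n)\in K^n$, set $T_0^a:=\id$ and $T_j^a:=s_j^{a_j}\circ T_{j-1}^a$. Writing $x':=T_n^ax$, we have
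\[
T_j^ax=(x_1',\dots,x_j',x_{j+1},\dots,x_n).
\]
Here $x'_j=x_j\theta(a_j)$, for an automorphism $\theta$ which depends only on $x$ and $a_1,\dots,a_{j-1}$. Consequently, if $(x,a)$ is Haar distributed in $K^{2n}$, so is $(x,x')$. In particular $h(x_j)\ne h(x_j')$ for all $j$ almost surely, and then the points $T_0^ax,\dots,T_n^ax$ lie in distinct $S_n$-orbits.

By Fubini's theorem we can fix $a$ such that, for a set of $x\in P$ of positive measure, these orbits are distinct and $T_n^ax\in Q$. By Remark \ref{remark-shrinking}, this set has a compact subset $P_0$ of positive measure such that the blocks $T_j^a(S_nP_0)$ are pairwise disjoint. The transpositions of consecutive blocks belong to $G$ by Lemma \ref{lemma-coordinate-swaps}. Hence so does the transposition of the first and the last block, and we take $T:=T_n^a$.
\end{proof}

\begin{lemma}\label{lemma-all-swaps}
Every swap $\sw(R,D)$ belongs to $G$.
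\end{lemma}
\begin{proof}
Let $\epsilon>0$. We claim that there is $T\in\Cc$ with
\begin{equation}\label{eq-approximate-swap}
TD=RD,\qquad d(Tx,Rx)\le3\epsilon\ \text{ for }x\in D,\qquad\sw(T,D)\in G.
\end{equation}
Write $RD=S_n\Sigma$ with $\Sigma\subset Y_n$. After partitioning $D$ into finitely many saturated sets, we may assume that $\Sigma$ has diameter at most $\epsilon$. Let $N\subset S_n$ be an open neighbourhood of the identity which moves the points of $K^n$ by at most $\epsilon$. Set $Q:=N\Sigma$ and $P:=R^{-1}Q$. Then $Q$ has diameter at most $3\epsilon$. By Lemma \ref{lemma-transversal}, every saturated subset of $RD$ of positive measure meets $Q$ in positive measure, and the same holds for $D$ and $P$.

Take a maximal family of pairs $(T_i,D_i)$, with $T_i\in\Cc$, satisfying the following conditions. The sets $D_i\subset D$ are saturated, pairwise disjoint and of positive measure. The sets $T_iD_i$ are pairwise disjoint and contained in $RD$. Finally, $d(T_ix,Rx)\le3\epsilon$ on $D_i$ and $\sw(T_i,D_i)\in G$. This family is countable, and the sets
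\[
D':=D\setminus\bigcup_iD_i\quad\text{and}\quad D'':=RD\setminus\bigcup_iT_iD_i
\]
have the same measure.

If this measure were positive, Lemma \ref{lemma-transport} applied to $P\cap D'$ and $Q\cap D''$ would provide $T'$ and $P_0$. For $x\in P_0$ both $T'x$ and $Rx$ lie in $Q$, so $d(T'x,Rx)\le3\epsilon$. By equivariance this inequality holds on $S_nP_0$, and the pair $(T',S_nP_0)$ contradicts maximality. Thus $D'$ and $D''$ are null, and $T:=\prod_i\sw(T_i,D_i)$ satisfies (\ref{eq-approximate-swap}).

As $\epsilon\to0$, the unitary operators $L^2(RD)\to L^2(D)$ induced by $T$ converge strongly to the one induced by $R$. So do their inverses. Therefore $\sw(T,D)$ converges to $\sw(R,D)$.
\end{proof}

\begin{lemma}\label{lemma-swaps-generate}
The swaps generate a dense subgroup of $\Cc$.
\end{lemma}
\begin{proof}
Let $R\in\Cc$, with support $A:=\{x:Rx\ne x\}$. It is enough to multiply $R$ by swaps so as to obtain a support of measure at most $\frac23\mu(A)$, since we may then iterate.

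Let $A_0\subset A$ be the saturated set where $Rx\in S_nx$. It is $R$-invariant. Since $\nu_n$ is atomless, (\ref{eq-centralizer}) provides a swap exchanging two halves of $A_0$. After composing $R$ with it, we may assume that $R$ preserves no orbit in $A$. Choose a saturated set $D\subset A$ with $D\cap RD=\emptyset$ which is maximal up to null sets. By Remark \ref{remark-shrinking} and maximality, $A=D\cup RD\cup R^{-1}D$. Hence $\mu(D)\ge\mu(A)/3$, and $\sw(R,D)\circ R$ is supported in $A\setminus D$.
\end{proof}

Lemmas \ref{lemma-all-swaps} and \ref{lemma-swaps-generate} together prove Proposition \ref{prop-shears}.

\section{The closure of the action and the decomposition of \texorpdfstring{$L^2$}{L2}}\label{section-closure}

\subsection{The closure of \texorpdfstring{$\IA_n$}{IAn}}

\begin{theorem}\label{th-main}
Let $n\ge3$ and let $K_1,\dots,K_r$ be pairwise non-isomorphic simple groups. Then the image of $\IA_n$ is dense in $\Cc_n(K_1)\times\dots\times\Cc_n(K_r)$. In particular, for every simple group $K$, the image of $\Out(F_n)$ is dense in the group of invertible measure-preserving transformations of $K^n/S_n$.
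\end{theorem}
\begin{proof}
Let $w$ be an element of the commutator subgroup of the free group on the generators other than the $j$-th. The transformation $x_j\mapsto x_jw(\hat x_j)$ is induced by an element of $\IA_n$. Fix $i$, and apply Corollary \ref{cor-words} with $m=n-1$, with $f_i$ arbitrary and with the other maps equal to $1$. It shows that the closure of $\IA_n$ contains every tuple consisting of a shear in the $i$-th factor and the identity in the others. By Proposition \ref{prop-shears} it contains the whole $i$-th factor, which proves the first statement. The second one follows because the continuous homomorphism $T\mapsto\overline T$ given by (\ref{eq-centralizer}) is surjective.
\end{proof}

\subsection{The decomposition for \texorpdfstring{$K$}{K} simple}

Let $K$ be simple. We write $L^2_0$ for the orthogonal complement of the constants. Given an irreducible unitary representation $\sigma$ of $S_n$ on $V_\sigma$, let $\Hh_\sigma$ be the space of square-integrable $S_n$-equivariant maps $K^n\to V_\sigma$ with integral zero. The last condition is automatic if $\sigma$ is non-trivial, and then $\Hh_\sigma=L^2(Y_n;V_\sigma)$. If $\sigma$ is trivial, $\Hh_\sigma=L^2_0(Y_n)$. By the Peter--Weyl theorem,
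\begin{equation}\label{eq-peter-weyl}
L^2_0(K^n)=\bigoplus_\sigma V_\sigma^*\otimes\Hh_\sigma
\end{equation}
as a representation of $S_n\times\IA_n$.

\begin{theorem}\label{th-duality}
For $n\ge3$, the representations $\Hh_\sigma$ of $\IA_n$ are irreducible and pairwise non-isomorphic.
\end{theorem}
\begin{proof}
By Theorem \ref{th-main} we may replace $\IA_n$ by $\Cc_n(K)$, for which the argument is standard. Given a measurable set $A\subset Y_n$ and $s\in S_n$, consider the element (\ref{eq-centralizer}) with $\overline T=\id$, and with $c=s$ on $A$ and $c=1$ elsewhere. Average its action on $\Hh_\sigma$ over $s$. The result is the identity if $\sigma$ is trivial, and multiplication by the indicator function of $Y_n\setminus A$ otherwise.

Taking $A=Y_n$, we see that there are no non-zero intertwiners between $\Hh_\sigma$ and $\Hh_{\sigma'}$ when exactly one of $\sigma$ and $\sigma'$ is trivial. If both are non-trivial, an intertwiner commutes with $L^\infty(Y_n)$. It is therefore a measurable field of linear maps $V_\sigma\to V_{\sigma'}$, and these commute with $S_n$. By Schur's lemma it vanishes unless $\sigma\cong\sigma'$, in which case it is a scalar function. This function is invariant under $\Aut(Y_n,\nu_n)$, hence constant.

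Finally, let $L$ be an operator on $L^2_0(Y_n)$ commuting with $\Aut(Y_n,\nu_n)$. If $0<\nu_n(A)<1$, the vectors fixed by the stabilizer of $A$ are the multiples of $v_A:=1_A-\nu_n(A)$. So $Lv_A=\lambda_Av_A$ for some scalar $\lambda_A$. For a partition of $Y_n$ into three sets of positive measure, the three vectors are pairwise independent and have sum zero, so the three scalars agree. Given any $A$ and $A'$, we may compare them with small disjoint subsets of their complements, and we find $\lambda_A=\lambda_{A'}$. The vectors $v_A$ span a dense subspace, so $L$ is scalar.
\end{proof}

\begin{corollary}\label{cor-simple}
Let $n\ge3$ and let $K$ be simple. Then $L^2_0(K^n/K)$ is a finite sum of irreducible representations of $\Out(F_n)$. Their isomorphism classes correspond to the $\Out(K)$-conjugacy classes of pairs $(Z',\sigma)$, where $Z'$ is a subgroup of $Z$ and $\sigma$ is an irreducible representation of its stabilizer $\Out(K)_{Z'}$. The multiplicity of $(Z',\sigma)$ is $[\Out(K):\Out(K)_{Z'}]\dim\sigma$.
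\end{corollary}
\begin{proof}
The space $L^2_0(K^n/K)$ is the part of (\ref{eq-peter-weyl}) indexed by the representations of the finite group $\overline S_n:=Z^n\rtimes\Out(K)$. By Theorem \ref{th-duality}, the commutant of $\IA_n$ on this space is the group algebra $\C[\overline S_n]$, acting faithfully. Conjugation by $\Aut(F_n)$ fixes $\Out(K)$ and acts on $Z^n$ through $\GL(n,\Z)$. The commutant of $\Out(F_n)$ is therefore the crossed product
\begin{equation}\label{eq-commutant}
\C[Z^n]^{\GL(n,\Z)}\rtimes\Out(K).
\end{equation}

The Fourier transform identifies $\C[Z^n]$ with the algebra of functions on $\widehat Z^n$. The group $\widehat Z$ is cyclic or isomorphic to $(\Z/2)^2$. Two $n$-tuples in $\widehat Z$ lie in the same $\GL(n,\Z)$-orbit if and only if they generate the same subgroup, by the Euclidean algorithm in the first case and by linear algebra in the second. Taking annihilators, $\C[Z^n]^{\GL(n,\Z)}$ becomes the algebra of functions on the set of subgroups of $Z$. The simple modules of (\ref{eq-commutant}) are thus induced from the pairs $(Z',\sigma)$, and their dimensions are the stated multiplicities.
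\end{proof}

For instance, if $N\ge3$ then $L^2_0(\SU(N)^n/\SU(N))$ is multiplicity free, with two irreducible summands for each divisor of $N$.

\subsection{The decomposition for \texorpdfstring{$K$}{K} semisimple}

\begin{corollary}\label{cor-semisimple}
Let $n\ge3$ and let $K$ be a compact connected semisimple Lie group. Then $L^2(K^n/K)$ is a finite sum of irreducible representations of $\IA_n$, and also of $\Out(F_n)$.
\end{corollary}
\begin{proof}
It suffices to show that the commutant of $\IA_n$ has finite dimension. Pullback embeds $L^2(K^n/K)$ in the corresponding space for the universal cover. So we may assume that $K=\prod_iK_i^{k_i}$, with the $K_i$ simple and pairwise non-isomorphic. Then $K^n/K=\prod_iX_i^{k_i}$, where $X_i:=K_i^n/K_i$. By Theorem \ref{th-main}, we may replace $\IA_n$ by $\prod_i\Cc_n(K_i)$, the $i$-th factor acting diagonally on $X_i^{k_i}$.

By Lemma \ref{lemma-transversal}, each $X_i$ is measurably the product of a finite set with $[0,1]$. By (\ref{eq-centralizer}), $\Cc_n(K_i)$ contains all measure-preserving transformations of this interval. Cut the intervals into $2^N$ equal subintervals. This partitions $\prod_iX_i^{k_i}$ into boxes, and we let $E_N$ be the space of functions constant on each box. These spaces increase with $N$, and their union is dense.

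The group of measure-preserving transformations of an interval contains a weakly mixing element, so it acts ergodically on every power of the interval. Hence $E_N$ is precisely the space of vectors fixed by all the transformations of the intervals which preserve each subinterval. In particular, the commutant preserves $E_N$. Its restriction to $E_N$ commutes with the finite group permuting the subintervals of each interval. The dimension of this restriction is therefore at most the number of orbits of that group on pairs of boxes, which is bounded independently of $N$.
\end{proof}

\subsection{Joinings and normal subgroups}

Let $K$ be simple and $n\ge3$. A \textbf{self-joining} is an $\IA_n$-invariant probability measure on $K^n\times K^n$ whose two marginals are $\mu$.

\begin{corollary}\label{cor-joinings}
Every ergodic self-joining $\lambda$ is either $\mu\times\mu$, or the image of $\mu$ under $x\mapsto(x,sx)$ for some $s\in S_n$.
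\end{corollary}
\begin{proof}
The set $\Delta:=\{(x,sx):x\in\Omega_n,\ s\in S_n\}$ is invariant, and $s$ is an invariant function on it. If $\lambda(\Delta)=1$, the second alternative holds.

Otherwise $\lambda(\Delta)=0$. Since the marginals of $\lambda$ are $\mu$, Theorem \ref{th-main} implies that $\lambda$ is $\Cc_n(K)$-invariant. Let $A_1$ and $A_2$ be disjoint saturated sets. By (\ref{eq-centralizer}), the elements of $\Cc_n(K)$ supported in $A_1$ act ergodically on $A_1$. For $B_2\subset A_2$, the measure $B_1\mapsto\lambda(B_1\times B_2)$ on $A_1$ is invariant under them and absolutely continuous, so it is a multiple of $\mu$. By symmetry, $\lambda$ is a multiple of $\mu\times\mu$ on $A_1\times A_2$. Countably many such products cover $\Omega_n^2\setminus\Delta$, so $\lambda$ is absolutely continuous with respect to $\mu\times\mu$. The latter is ergodic, because by Theorem \ref{th-duality} the space $L^2_0(K^n)$ has no non-zero finite-dimensional subrepresentation. Thus $\lambda=\mu\times\mu$.
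\end{proof}

\begin{corollary}\label{cor-normal}
Every subnormal subgroup of $\Out(F_n)$ either acts trivially on $K^n/S_n$, or has dense image in its group of invertible measure-preserving transformations. In the second case it acts irreducibly on $L^2_0(K^n/S_n)$.
\end{corollary}
\begin{proof}
The closure of a normal subgroup of a dense subgroup is normal. By a theorem of Fathi \cite{fathi}, the group of invertible measure-preserving transformations of an atomless standard probability space has no non-trivial proper normal subgroup. The first statement follows from Theorem \ref{th-main} by induction along a subnormal series. The second follows from the last paragraph of the proof of Theorem \ref{th-duality}.
\end{proof}

\begin{remark}
The group $\Aut(F_5)$ has Kazhdan's property (T), by Kaluba--Nowak--Ozawa \cite{KNO}. Theorem \ref{th-main} therefore shows that the group of invertible measure-preserving transformations of $[0,1]$ has a dense finitely generated subgroup with property (T). This recovers the fact that it has a finite Kazhdan set, which is due to Ibarluc\'ia \cite{ibarlucia}.
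\end{remark}

\begin{thebibliography}{99}

\bibitem{abert} M. Ab\'ert, \emph{On the probability of satisfying a word in a group}, J. Group Theory \textbf{9} (2006), 685--694.

\bibitem{fathi} A. Fathi, \emph{Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple}, Israel J. Math. \textbf{29} (1978), 302--308.

\bibitem{fisher} D. Fisher, \emph{$\Out(F_n)$ and the spectral gap conjecture}, Int. Math. Res. Not. (2006).

\bibitem{gelander} T. Gelander, \emph{On deformations of $F_n$ in compact Lie groups}, Israel J. Math. \textbf{167} (2008), 15--26.

\bibitem{gilman} R. Gilman, \emph{Finite quotients of the automorphism group of a free group}, Canad. J. Math. \textbf{29} (1977), 541--551.

\bibitem{goldman-problems} W. M. Goldman, \emph{Mapping class group dynamics on surface group representations}, Problems on mapping class groups and related topics, Proc. Sympos. Pure Math., vol. 74, Amer. Math. Soc., 2006, 189--214.

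\bibitem{goldman-free} W. M. Goldman, \emph{An ergodic action of the outer automorphism group of a free group}, Geom. Funct. Anal. \textbf{17} (2007), 793--805.

\bibitem{hall} P. Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. \textbf{7} (1936), 134--151.

\bibitem{ibarlucia} T. Ibarluc\'ia, \emph{Infinite-dimensional Polish groups and Property (T)}, Invent. Math. \textbf{223} (2021), 725--757.

\bibitem{KNO} M. Kaluba, P. W. Nowak and N. Ozawa, \emph{$\Aut(\mathbb F_5)$ has property (T)}, Math. Ann. \textbf{375} (2019), 1169--1191.

\bibitem{kawada-ito} Y. Kawada and K. It\^o, \emph{On the probability distribution on a compact group. I}, Proc. Phys.-Math. Soc. Japan \textbf{22} (1940), 977--998.

\bibitem{kechris-classical} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol. 156, Springer, 1995.

\bibitem{kechris-global} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Mathematical Surveys and Monographs, vol. 160, Amer. Math. Soc., 2010.

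\bibitem{lubotzky-survey} A. Lubotzky, \emph{Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 609--643.

\bibitem{lubotzky-words} A. Lubotzky, \emph{Images of word maps in finite simple groups}, Glasg. Math. J. \textbf{56} (2014), 465--469.

\bibitem{maurer-rhodes} W. D. Maurer and J. L. Rhodes, \emph{A property of finite simple non-abelian groups}, Proc. Amer. Math. Soc. \textbf{16} (1965), 552--554.

\bibitem{thom} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. \textbf{56} (2013), 424--433.

\end{thebibliography}

\end{document}
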